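\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\kcut}{\textsf{Max-}k\textsf{-Cut}}
\newcommand{\kcol}{k\textsf{-Coloring}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator*{\argmax}{argmax}

\begin{document}

\title{Optimal $\NP$-hardness for Max-$k$-Cut and $k$-Coloring\\ for all large $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
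We show that for every sufficiently large $k$, the Frieze--Jerrum ratio is the exact approximation threshold of Max-$k$-Cut. Under randomized reductions this holds even on $k$-colorable graphs. The main step is a proof of the Standard Simplex Conjecture of Isaksson and Mossel at correlation $-\frac{1}{k-1}$, for all sufficiently large $k$ and in every dimension.
\end{abstract}

\section{Introduction}

In the $\kcut$ problem, one colors the vertices of a graph with $k$ colors so that as many edges as possible are bichromatic. Following Austrin, O'Donnell, Tan, and Wright~\cite{AOTW}, we call the problem $\kcol$ when the graph is promised to be $k$-colorable. They single out its exact approximability as an important open question.

The benchmark for both problems is the semidefinite programming algorithm of Frieze and Jerrum~\cite{FJ}. Its approximation ratio is
\[
\alpha_k=\Pr\Bigl[\argmax_i X_i\neq\argmax_i Y_i\Bigr],
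\]
where $(X_1,Y_1),\dots,(X_k,Y_k)$ are independent pairs of standard Gaussians, each with correlation $-\frac1{k-1}$. For example, $\alpha_3\approx0.836$, and $\alpha_k=1-\frac1k+(2+o(1))\frac{\ln k}{k^2}$. Our main result is that this ratio is optimal for all but finitely many $k$:

\begin{theorem}\label{thm:hard}
There is a $k_0$ such that the following hold for all $k\ge k_0$ and $\eps>0$.
\begin{enumerate}
\item It is $\NP$-hard to $(1-\eps,\alpha_k+\eps)$-decide $\kcut$.
\item It is $\NP$-hard, under randomized reductions, to $(1,\alpha_k+\eps)$-decide $\kcol$.
\end{enumerate}
\end{theorem}

To $(c,s)$-decide a problem is to distinguish instances of optimum at least $c$ from instances of optimum less than $s$. The soundness obtained in~\cite{AOTW} is $\frac{16}{17}$ for $k=3$ and about $1-\frac1{17k}$ in general. Ni~\cite{Ni} recently improved these constants in several cases with $k\le20$.

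Stronger bounds were derived from Khot's conjectures. Guruswami and Sinop~\cite{GS} obtained $1-\frac1k+O(\frac{\ln k}{k^2})$ with perfect completeness from the $2$-to-$1$ Conjecture. Khot, Kindler, Mossel, and O'Donnell~\cite{KKMO} obtained $1-\frac1k+(2+o(1))\frac{\ln k}{k^2}$ with imperfect completeness from the Unique Games Conjecture. Proofs of both conjectures have now appeared in preprints of OpenAI~\cite{UG,TwoToOne}, and Fei, Minzer, and Wang~\cite{FMW} have proved the $4$-to-$1$ Conjecture. Our reduction starts from~\cite{UG}.

Even with these conjectures available, the exact threshold depends on a question in Gaussian geometry. Isaksson and Mossel~\cite{IM} showed that Unique Games hardness at $\alpha_k$ follows from the negative-correlation case of their \emph{Standard Simplex Conjecture}. This case asserts that the best way to color Gaussian space with $k$ colors, so as to separate two negatively correlated points, is by the largest of $k$ coordinates. We prove it at the correlation that $\kcut$ requires:

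\begin{theorem}\label{thm:simplex}
Let $k\ge k_0$ and $n\ge1$. Let $X,Y$ be standard Gaussian vectors in $\R^n$ with correlation $-\frac1{k-1}$. For every measurable function $f$ from $\R^n$ to the probability simplex $\Delta_k\subset\R^k$,
\[
\E\la f(X),f(Y)\ra\ge1-\alpha_k .
\]
For $n\ge k$, equality holds only if $f$ is, almost everywhere and up to an orthogonal change of variables, the indicator vector of $\argmax_{i\le k}x_i$.
\end{theorem}

The case $k=2$ of the Standard Simplex Conjecture is Borell's theorem~\cite{Bor}. For $k=3$, Heilman and Tarter~\cite{HT} treated small positive correlations, and Heilman~\cite{Hei} recently proved enough of the conjecture to obtain sharp hardness for Max-$3$-Cut. The limiting problem of minimizing perimeter was solved by Milman and Neeman~\cite{MN}. On the other hand, the analogous statement for parts of unequal measure is false~\cite{HMN}. To our knowledge, the optimality of $\alpha_k$ was not previously known for any $k\ge4$.

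Theorem~\ref{thm:simplex} uses no complexity-theoretic input. The constant $k_0$ given by our proof is very large, and the cases $4\le k<k_0$ remain open.

\subsection{Our techniques}

The difficulty in Theorem~\ref{thm:simplex} is that the simplex wins by very little. Any $k$ nearly orthogonal vectors define a nearly optimal partition. An exact result therefore requires a quantitative gain at the first Hermite level, large enough to pay for all the other levels.

We measure the distance from $f$ to the simplex partition by a \emph{deficit} $D$. Hypercontractivity shows that the levels three and higher can help $f$ by at most about $k^{-4}D$. The same argument gives only $k^{-3}D$ at level two, which is too weak. However, level two enters the objective convexly. We can thus combine it with levels zero and one into a question about the maximum of $k$ correlated Gaussians of unequal variances. We show that these three levels together hurt $f$ by at least $k^{-3.2}D$. All of these estimates have additive errors $k^{-\omega(1)}$. To remove the errors, we take a minimizer and magnify its difference from the simplex until the estimates can detect it.

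Our comparison of Gaussian maxima builds on the correlation inequality for centered log-concave functions of Nakamura and Tsuji~\cite{NT} (see also~\cite{MNT}), and on the doubling argument used in that line of work. Centering one-sided thresholds by an exponential tilt is, as we recall it, the key idea in Mulgund's proof of the Weak Simplex Conjecture~\cite{Mul}. We reprove what we use from these works. What we add is a stability term of nearly the right order and the treatment of unequal variances.

For perfect completeness, we use colorings by points of a discrete circle, with one unit of slack on most edges. We arrange for the remaining edges to have small spectral norm. After random sparsification they form a small fraction of every cycle, and a potential argument in the style of Minty~\cite{Min} repairs them all. Resampling coordinates of a tuple is borrowed from Raghavendra and Steurer~\cite{RS}. Sparsifying to large girth is a standard idea going back to Erd\H{o}s; see~\cite{FV}.

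\subsection{Organization}

Section~\ref{sec:prelims} contains definitions and the results we quote. Section~\ref{sec:test} gives the $\kcol$ test and reduces its soundness to Theorem~\ref{thm:simplex}. That theorem is proved in Section~\ref{sec:analysis}, the main part of the paper. Section~\ref{sec:hardness} proves Theorem~\ref{thm:hard}. Two technical lemmas are proved in the appendices.

\section{Preliminaries}\label{sec:prelims}

Throughout, $k$ is sufficiently large, and
\[
\rho=\tfrac1{k-1},\qquad L=\ln k,\qquad t=\sqrt{2\ln k}.
\]
The notation $\Ot(\cdot)$ hides a fixed power of $L$. A quantity is \emph{negligible}, written $\negl$, if it is bounded by a function of $k$ alone which is $k^{-\omega(1)}$. All estimates are uniform in the dimension $n$. For a matrix, $\|\cdot\|$ is the Frobenius norm unless stated otherwise.

\subsection{Definitions of problems}

\paragraph{\textsf{Max-$k$-Cut}:} An instance is a graph with a probability distribution on its edges. The value of a $k$-coloring is the probability that a random edge is bichromatic.

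\paragraph{\textsf{Unique Games}:} An instance is a bipartite graph on $U\cup W$, a distribution on its edges, and a permutation $\pi_e$ of $[R]$ for each edge. A labeling $\ell$ satisfies $e=(u,w)$ if $\pi_e(\ell(w))=\ell(u)$.

\begin{theorem}[\cite{UG}]\label{thm:ug}
For every $\eps_0\in(0,\frac12)$ there is an $R$ such that it is $\NP$-hard to $(1-\eps_0,\eps_0)$-decide unweighted bipartite Unique Games with $R$ labels.
\end{theorem}

We may assume that the $W$-endpoint of a random edge is uniform. To arrange this, replace each $w$ by $\deg(w)$ copies and divide each of its edges evenly among them. The optimum does not change.

\subsection{Hermite analysis}

Expectations and norms on $\R^n$ refer to the standard Gaussian measure. We write $g^{=d}$ for the degree-$d$ Hermite part of $g$, and set $W_d(g)=\|g^{=d}\|_2^2$ and $T_rg=\sum_dr^dg^{=d}$. For vector-valued functions, inner products and squared norms are summed over coordinates. If $X,Y$ have correlation $r$, then $\E\la g(X),g(Y)\ra=\la g,T_rg\ra$.

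Hypercontractivity states that $\|T_rg\|_2\le\|g\|_{1+r^2}$, and that $\|g^{=d}\|_p\le(p-1)^{d/2}\|g^{=d}\|_2$ for $p\ge2$. By separating the cases $\E|g|\ge e^{-1-L^2}$ and $\E|g|<e^{-1-L^2}$, we get
\begin{equation}\label{eq:hyper}
\|T_{1/L}g\|_2\le e\E|g|+e^{-L^2}\qquad\text{for }g:\R^n\to[-1,1].
\end{equation}
Also, $\|\partial_\nu g^{=d}\|_2\le\sqrt d\,\|g^{=d}\|_2$ for every unit vector $\nu$.

For $n\ge k$, let $A_i=\{x:x_i=\max_{j\le k}x_j\}$ and $f^*=(\one_{A_1},\dots,\one_{A_k})$. Define
\[
F(f)=\la f,T_{-\rho}f\ra=\sum_d(-\rho)^dW_d(f),\qquad\text{so that}\quad F(f^*)=1-\alpha_k.
\]

\begin{proposition}
The Frieze--Jerrum algorithm has approximation ratio at least $\alpha_k$.
\end{proposition}
\begin{proof}
An edge whose vectors have inner product $r\in[-\rho,1)$ contributes $\frac{1-r}{1+\rho}$ to the relaxation. It is cut with probability $1-\la f^*,T_rf^*\ra=(1-r)\sum_jc_jr^j$, where $c_j=\sum_{d>j}W_d(f^*)$. The $c_j$ are nonnegative and nonincreasing, so $\sum_jjc_jr^{j-1}\ge0$ for $r\ge-\frac12$. The worst case is therefore $r=-\rho$.
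\end{proof}

\subsection{Gaussian estimates}

Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function. Put $\Lambda=-\ln\Phi$ and $H=-\Lambda'=\varphi/\Phi$. We use the following standard facts.
\begin{itemize}
\item $H$ is a decreasing bijection $\R\to(0,\infty)$, with $H(1)>\frac14$, $H(2)<0.1$, and $H(z)\le1+|z|$. The function $z+H(z)$ increases from $0$ to $\infty$.
\item $\Lambda''(z)=H(z)(z+H(z))$ lies in $(0,1)$, and is at most $\frac12$ for $z\ge1$.
\item Let $Z_*$ be the maximum of $k$ independent standard Gaussians, and let $\tau=\E Z_*$. Then $Z_*$ has density $k\Phi^kH$, mean $\tau=t+o(1)$, and variance $o(1)$. It lies outside $[\tau-1,L]$ with negligible probability. For fixed $c$, we have $H(\tau+c)=e^{-(c+o(1))t}/k$.
\end{itemize}

\begin{theorem}[\v{S}id\'ak~\cite{Sid}]\label{thm:sidak}
Let $X$ be a centered Gaussian vector, and let each $p_i\ge0$ be even and nonincreasing on $[0,\infty)$. Then $\E\prod_ip_i(X_i)\ge\prod_i\E p_i(X_i)$.
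\end{theorem}

\subsection{Influences}

Fix a real orthonormal basis $\chi_0=1,\chi_1,\dots,\chi_{q-1}$ for functions on $\Z_q$. A function $f$ on $\Z_q^N$ is a multilinear polynomial in the quantities $\chi_j(x_i)$, $j\ge1$. Its \emph{low-degree influence} $\Inf_i^{\le d}(f)$ is the sum of the squared coefficients of the monomials of degree at most $d$ which involve coordinate $i$. It is convex in $f$, and $\sum_i\Inf_i^{\le d}(f)\le d\|f\|_2^2$.

\begin{theorem}[Invariance principle~\cite{MOO}]\label{thm:moo}
For every $q$, $b\in(0,1)$, and $\eta>0$, there are $d$ and $\iota>0$ with the following property. Suppose $f:\Z_q^N\to[0,1]$ has $\Inf_i^{\le d}(f)\le\iota$ for all $i$. Let $Q$ be its polynomial, with each monomial of degree $j$ multiplied by $b^j$. Then $\E[\mathrm{dist}(Q(X),[0,1])^2]\le\eta$, where $X$ consists of independent standard Gaussians.
\end{theorem}

\section{The $\kcol$ test}\label{sec:test}

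Let $q=km$, and write $|s|$ for the circular distance from $s\in\Z_q$ to $0$. Divide $\Z_q$ into $k$ arcs of $m$ consecutive points, one for each color. Points at distance at least $m$ receive different colors. Our test uses steps of length at least $m+1$. The extra unit costs almost nothing spectrally:

\begin{lemma}\label{lem:steps}
For every $\eta>0$ there are $m$ and a symmetric rational distribution $\mathcal S$ on $\{s\in\Z_q:|s|\ge m+1\}$ whose nontrivial Fourier coefficients all lie in $[-\rho-\eta,1)$.
\end{lemma}
\begin{proof}
Take $J\ge9/\eta$ and $m=2^{J+2}$. Choose $j\in\{0,\dots,J-1\}$, $c\in[k-1]$, and $w\in\{-2^j,\dots,2^j\}$ uniformly. Output
\[
s=cm+w+2^{j+1}\bigl(\one[c=1]-\one[c=k-1]\bigr).
\]
This distribution is symmetric and has the required support. The support contains two consecutive residues, so the nontrivial coefficients are less than $1$.

Fix a frequency $a\ne0$, let $x$ be the distance from $a/q$ to $\Z$, and condition on $j$. The coefficient is within $6\pi2^jx$ of $\E e^{2\pi iac/k}\ge-\rho$. Averaging over $w$ shows that its absolute value is at most $1/(4\cdot2^jx)$. The minimum of these two error terms sums over $j$ to at most $9$.
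\end{proof}

The test is:

\begin{center}\framebox{$\kcol$ Test}\end{center}
\qquad Given a function $f:\Z_q^N\to\Delta_k$:
\begin{itemize}
\item Choose $x\in\Z_q^N$ uniformly, and set $y=x+s$ with $s\sim\mathcal S^N$.
\item Draw colors independently from $f(x)$ and $f(y)$, and test that they differ.
\end{itemize}

A dictator, which outputs the color of one coordinate, always passes. Functions with no influential coordinate cannot beat the Frieze--Jerrum ratio:

\begin{lemma}\label{lem:test}
Let $\eta\le\frac1{10}$. There are $d$ and $\iota>0$ such that every $f:\Z_q^N\to\Delta_k$ with $\max_i\Inf_i^{\le d}(f)\le\iota$ passes with probability at most $\alpha_k+4\eta$.
\end{lemma}
\begin{proof}[Proof (assuming Theorem~\ref{thm:simplex}).]
Take the $\chi_j$ to be eigenfunctions of convolution by $\mathcal S$, with eigenvalues $\lambda_j$. Let $\rho'=\rho+2\eta$. Choose $b<1$ so that $r_j=\lambda_j/b^2\in[-\rho',1]$ for all $j\ge1$. Form $Q=(Q_1,\dots,Q_k)$ as in Theorem~\ref{thm:moo}. The failure probability is $\E\la Q(X),Q(Y)\ra$, where the Gaussian pairs $(X_{ij},Y_{ij})$ are independent and have correlation $r_j$.

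We have $\sum_cQ_c=1$ identically. By Theorem~\ref{thm:moo}, for suitable $d$ and $\iota$ the function $Q$ is within $L^2$-distance $\eta$ of a $\Delta_k$-valued function $Q'$. Replacing $Q$ by $Q'$ changes the expectation by at most $2\eta$.

Put $a_j=(r_j+\rho')/(1+\rho')\in[0,1]$. We may write
\[
X_{ij}=\sqrt{a_j}\,Z_{ij}+\sqrt{1-a_j}\,X'_{ij},\qquad Y_{ij}=\sqrt{a_j}\,Z_{ij}+\sqrt{1-a_j}\,Y'_{ij},
\]
where $X',Y'$ have correlation $-\rho'$ and are independent of $Z$. Given $Z$, the expectation is $\la g,T_{-\rho'}g\ra$ for a $\Delta_k$-valued $g$. Since $|\rho'^j-\rho^j|\le2\eta$ for all $j$, this is at least $F(g)-2\eta\ge1-\alpha_k-2\eta$.
\end{proof}

\section{Gaussian analysis}\label{sec:analysis}

By adding unused coordinates, assume $n\ge k$. For $f:\R^n\to\Delta_k$, let $\mu_i=\E f_i$, and let $M=M(f)$ be the $k\times n$ matrix with rows $\E[f_i(x)x]$. Its rows sum to zero, and $W_1(f)=\|M\|^2$. We identify a $k\times k$ matrix with the $k\times n$ matrix obtained by appending zero columns. By symmetry,
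\[
M^*:=M(f^*)=\rho\tau P,\qquad\text{where }P=I-\tfrac1k\one\one^\top.
\]
Writing $\tr M=\sum_iM_{ii}$, define the \emph{deficit}
\[
D(f)=\E\Bigl[\max_{i\le k}x_i-\sum_if_i(x)x_i\Bigr]=\tau-\tr M\ge0.
\]

Call $f$ \emph{balanced} if $\mu_i\le3/k$ for all $i$. Call it \emph{aligned} if $M$ is a symmetric positive semidefinite $k\times k$ matrix. By the polar decomposition, every $f$ can be aligned by an orthogonal change of variables. This preserves $F$, and the resulting deficit is $\tau-\|M\|_*$, where $\|\cdot\|_*$ is the sum of the singular values.

Theorem~\ref{thm:simplex} follows from three lemmas.

\begin{lemma}\label{lem:trace}
If $f$ is balanced, then $\|T_{1/L}(f-f^*)\|_2^2\le\Ot(D(f)/k)+\negl$.
\end{lemma}

\begin{lemma}\label{lem:stable}
If $f$ is balanced and aligned, then $F(f)\ge F(f^*)+k^{-4}D(f)-\negl$.
\end{lemma}

For the third, write $E=T_{\sqrt\rho}$ and $S=T_{-\rho}f^*$. Minimization is always over functions $\R^n\to\Delta_k$.

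\begin{lemma}\label{lem:response}
The function $f^*$ minimizes $\la\cdot,S\ra$. Moreover, there is an absolute constant $C_0$ with the following property. For every unit vector $e\in L^2(\R^n;\R^k)$ there is a $v\in L^2(\R^n;\R^k)$ such that, for all $0<s\le1$ and every minimizer $f_s$ of $\la\cdot,S+sEe\ra$,
\[
\|E(f_s-f^*)-sv\|_2\le k^{C_0}s^{3/2}.
\]
\end{lemma}

The first two lemmas are proved below, and the third in Appendix~\ref{app:response}.

\begin{proof}[Proof of Theorem~\ref{thm:simplex} (assuming Lemmas~\ref{lem:trace}--\ref{lem:response}).]
The $\Delta_k$-valued functions form a weakly compact convex subset of $L^2$, and $T_{-\rho}$ is a compact operator. Hence $F$ has a minimizer. Let $f$ be any minimizer, and align it. We will show that $f=f^*$.

By first-order optimality, $f$ minimizes $\la\cdot,T_{-\rho}f\ra$. In particular, $\la f_i,T_{-\rho}f_i\ra\le\la f_i,T_{-\rho}f_j\ra$ for all $i,j$. Take $\mu_i$ largest and $\mu_j$ smallest. By~\eqref{eq:hyper}, the levels $d\ge1$ contribute $O(\rho L^2\mu_i^2)$ to each side. Thus $\mu_i\le(1+o(1))/k$, and $f$ is balanced.

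Let $h=f-f^*$ and $\eta=\|Eh\|_2$. Lemmas~\ref{lem:stable} and~\ref{lem:trace} show that $\eta$ is negligible. Suppose that $\eta>0$. Let $R=T_{-1}$, so that $T_{-\rho}=ERE$, and put $e=REh/\eta$. Then $T_{-\rho}f=S+\eta Ee$, so $f$ is a valid choice of $f_\eta$ in Lemma~\ref{lem:response}. It follows that $\|Re-v\|_2\le k^{C_0}\eta^{1/2}$.

Now fix $s=k^{-2C_0-12}\ge\eta$ and $\delta=2k^{-6}s$. Writing $h_u=f_u-f^*$, we have
\begin{equation}\label{eq:magnify}
\|Eh_u-uRe\|_2\le\delta\qquad\text{for }0<u\le s.
\end{equation}
We claim that $f_s$ contradicts Lemma~\ref{lem:stable}.

\emph{The value of $f_s$.} Let $\lambda=\la Re,e\ra$. The function $\Psi(u)=\min_g\la g-f^*,S+uEe\ra$ is concave and vanishes at $0$. Its derivative is $\la Eh_u,e\ra$ almost everywhere. So $\Psi(s)=\lambda s^2/2+O(s\delta)$, and
\[
\la h_s,S\ra=\Psi(s)-s\la Eh_s,e\ra=-\lambda s^2/2+O(s\delta).
\]
Also $\la h_s,T_{-\rho}h_s\ra=\la Eh_s,REh_s\ra=\lambda s^2+O(s\delta)$. Therefore
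\begin{equation}\label{eq:flat}
F(f_s)-F(f^*)=2\la h_s,S\ra+\la h_s,T_{-\rho}h_s\ra=O(k^{-6}s^2).
\end{equation}

\emph{The deficit of $f_s$.} By~\eqref{eq:magnify}, $s/2\le\|Eh_s\|_2\le2s$. Thus $f_s$ is balanced, and Lemma~\ref{lem:trace} gives $D(f_s)\ge s^2/4-\negl$.

It remains to check that aligning $f_s$ removes little of this deficit. The level-one part of~\eqref{eq:magnify} gives $M(f_s)=N+N'$, where
\[
N=M^*+(s/\eta)(M(f)-M^*),\qquad\|N'\|\le\delta\sqrt k.
\]
Here $N$ is a symmetric $k\times k$ matrix with $N\one=0$ and $\|N-M^*\|\le s\sqrt k$. Hence $N\succeq P/k$. Taking inverses on $\one^\perp$, which contains the columns of $N'$, we get
\[
\|M(f_s)\|_*\le\tfrac12\|N^{1/2}\|^2+\tfrac12\|N^{-1/2}M(f_s)\|^2=\tr M(f_s)+\tfrac12\|N^{-1/2}N'\|^2\le\tr M(f_s)+k^2\delta^2.
\]
After alignment, $f_s$ therefore has deficit at least $s^2/5$. Lemma~\ref{lem:stable} now gives $F(f_s)-F(f^*)\ge k^{-4}s^2/6$, contradicting~\eqref{eq:flat}. So $\eta=0$, and $f=f^*$.
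\end{proof}

\subsection{The higher levels}

Fix a balanced $f$, and write $h=f-f^*$ and $D=D(f)$.

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
Let $Y_i=\max_{j\le k,\,j\ne i}x_j$ and $G_i=x_i-Y_i$. The density of $G_i$ at $s$ is $\E\varphi(s+Y_i)$. When $|s|\le1/L$ and $|Y_i|\le L$, we have $\varphi(s+Y_i)\le e(1+L)(1-\Phi(Y_i))$. Since $\E[1-\Phi(Y_i)]=1/k$, the density is at most $4L/k$ on $[-1/L,1/L]$.

Let $\eta_i=\E|h_i|\le4/k$. Then $\Pr[|G_i|\le k\eta_i/(16L)]\le\eta_i/2$, and so $\E|h_iG_i|\ge k\eta_i^2/(32L)$. Pointwise, $\sum_i|h_iG_i|$ is at most twice $\max_ix_i-\sum_if_ix_i$. Hence $\sum_i\eta_i^2\le64LD/k$, and~\eqref{eq:hyper} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:high}
For $j\in\{2,3\}$, we have $\sum_{d\ge j}(-\rho)^d\bigl(W_d(f)-W_d(f^*)\bigr)\ge-\Ot(k^{-j-1})D-\negl$.
\end{lemma}
\begin{proof}
Let $g=\sum_{d\ge j}(-\rho)^d(f^*)^{=d}$. The left side equals $2\la h,g\ra+\sum_{d\ge j}(-\rho)^dW_d(h)$. The second term is at least $-(\rho L^2)^j\|T_{1/L}h\|_2^2$, so Lemma~\ref{lem:trace} handles it.

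For the first term, fix distinct $a,b\in[k]$ and let $\nu=(e_a-e_b)/\sqrt2$. Write $x=x^0+y\nu$ with $x^0\perp\nu$. Take $p=1+L^2$. By~\eqref{eq:hyper}, $\|(f_a^*)^{=d}\|_2=O(L^d/k)$, and so
\[
\|\partial_\nu g_a\|_p\le\sum_{d\ge j}\rho^d\sqrt d\,L^{d-1}\cdot O(L^d/k)=\Ot(k^{-j-1}).
\]
By symmetry, $g_a-g_b$ vanishes when $y=0$. Thus
\[
\frac{g_a(x)-g_b(x)}y=\int_0^1\partial_\nu(g_a-g_b)(x^0+sy\nu)\,ds.
\]
The density of $sy$ is at most $\varphi/s$. The quotient therefore has $L^p$-norm at most $\int_0^1s^{-1/p}ds\cdot\|\partial_\nu(g_a-g_b)\|_p=\Ot(k^{-j-1})$.

By Markov's inequality, outside a set of measure $k^2e^{-p}$ we have $|g_a-g_b|\le\Ot(k^{-j-1})|x_a-x_b|$ for all $a,b$. On $A_a$, we have $\la h(x),g(x)\ra=\sum_bf_b(g_b-g_a)$. Integrating gives $|\la h,g\ra|\le\Ot(k^{-j-1})D+\negl$, where the exceptional set is handled by Cauchy--Schwarz.
\end{proof}

\subsection{Levels zero, one, and two}

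The finite-dimensional statement we need is:

\begin{lemma}\label{lem:max}
Let $\sigma_i=1+\eps_i\in[k^{-1/2},L]$ satisfy $\sum_{i=1}^k\sigma_i^2=k$, and let $w_i=1/(\sigma_i\sqrt k)$. Let $X$ be a centered Gaussian vector with unit variances and covariance $C\succeq ww^\top$. Let $0\le\gamma\le k^{-0.9}$ and $b_i=\tau\eps_i+\tau\eps_i^2/4$. Then
\[
\E\max_i(\sigma_iX_i-\gamma X_i^2-b_i)+\frac1k\sum_ib_i\le\E[Z_*-\gamma Z_*^2]-\frac{|\eps|^2}k-k^{-2.1}\|C-I\|^2+\negl.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:stable} (assuming Lemma~\ref{lem:max}).]
Define $A\ge0$ by $W_1(f)=\rho A^2$. For $f^*$ this quantity equals $\tau$. By~\eqref{eq:hyper}, each row of $M$ has norm $O(L/k)$, so $A=O(L)$. Also $W_0(f)=\frac1k+\sum_i\delta_i^2$, where $\delta_i=\mu_i-\frac1k$.

If $\tau-A\ge D/2$, then levels zero and one contribute at least $\rho^2(\tau^2-A^2)\ge\rho^2\tau D/2$ to $F(f)-F(f^*)$. Lemma~\ref{lem:high} with $j=2$ then finishes the proof. So assume $\tau-A<D/2$. Since $f$ is aligned, $D\le\tau$, and hence $A>\tau/2$.

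\paragraph{The Gaussian vector.}
Let $V=M/(\rho A)$, with rows $v_i$. Then $\|V\|^2=k-1$. Let $\xi$ be a standard Gaussian independent of $x$, and define
\[
\sigma_i^2=|v_i|^2+\tfrac1k,\qquad X_i=\frac{\la v_i,x\ra+\xi/\sqrt k}{\sigma_i}.
\]
We have $|v_i|=O(t)$, so these satisfy the hypotheses of Lemma~\ref{lem:max}. Moreover $\sum_i\E[f_i\sigma_iX_i]=\la M,V\ra=A$.

The matrix $U=V+\frac1k\one\one^\top$ is positive semidefinite, with $(U^2)_{ij}=\sigma_i\sigma_jC_{ij}$ and $\|U\|^2=k$. Thus $\|U-I\|^2=2(k-1-\tr V)$, and
\[
D=\tau-\rho A\tr V=\tau-A+\tfrac12\rho A\|U-I\|^2.
\]
Comparing eigenvalues gives $\|U-I\|\le\|U^2-I\|$. Since $\tau-A<D/2$, we conclude that
\begin{equation}\label{eq:D}
D\le\rho A\|U^2-I\|^2\le\Ot(1/k)\bigl(\|C-I\|^2+|\eps|^2\bigr).
\end{equation}

\paragraph{Level two.}
Let $Q_i=\E[f_i(x)(xx^\top-I)]$. Then $\sum_iQ_i=0$ and $W_2(f)=\frac12\sum_i\|Q_i\|^2$.

For $f^*$, the matrix $Q_i^*$ is supported on the first $k$ coordinates, annihilates $\one$, and is invariant under the permutations fixing $i$. As $\sum_iQ_i^*=0$, this forces $Q_i^*=\beta(p_ip_i^\top-P/k)$, where $p_i=Pe_i$. The $(i,i)$ entry of $Q_i^*$ is $(\E Z_*^2-1)/k$, so $0<\beta=O(L/k)$.

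Put $y_i=v_i/\sigma_i$ and $\widetilde Q_i=\beta(y_iy_i^\top-\frac1k\sum_jy_jy_j^\top)$. Let $B=\sum_i\E[f_iX_i^2]$. Then
\[
W_2(f)\ge\sum_i\la Q_i,\widetilde Q_i\ra-\frac12\sum_i\|\widetilde Q_i\|^2=\beta(B-1)-\frac12\sum_i\|\widetilde Q_i\|^2.
\]
For $f=f^*$ this is an equality. In that case the $X_i$ are independent, $f^*$ selects the largest of them, and $B$ equals $B^*:=\E Z_*^2$.

To bound the last sum, write $|y_i|^2=1-\omega_i$ with $\omega_i=1/(k\sigma_i^2)$. Let $\Omega=\sum_i\omega_i$, which is at least $1$ by convexity. The $y_i$ span at most $k-1$ dimensions, so
\[
\beta^{-2}\sum_i\|\widetilde Q_i\|^2=\sum_i|y_i|^4-\frac1k\Bigl\|\sum_iy_iy_i^\top\Bigr\|^2\le\sum_i(1-\omega_i)^2-\frac{(k-\Omega)^2}{k(k-1)},
\]
again with equality for $f^*$. The right side exceeds its value at $\omega_i\equiv1/k$ by at most
\[
\sum_i(\omega_i-\tfrac1k)^2-(2-\tfrac4k)(\Omega-1)\le4|\eps|^2,
\]
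since $|\omega_i-\frac1k|=|\eps_i|(1+\sigma_i)/(k\sigma_i^2)\le2|\eps_i|$. Hence $W_2(f)-W_2(f^*)\ge\beta(B-B^*)-2\beta^2|\eps|^2$.

\paragraph{Combining the levels.}
Set $c=\rho^2(A+\tau)$ and $\gamma=\beta/(A+\tau)$. Then $k^{-2}\le c\le\Ot(k^{-2})$ and $\gamma=\Ot(1/k)$. Levels zero, one, and two contribute to $F(f)-F(f^*)$ at least
\[
|\delta|^2+c\bigl[(\tau-\gamma B^*)-(A-\gamma B)\bigr]-2\rho^2\beta^2|\eps|^2.
\]
Because $f$ takes values in $\Delta_k$,
\[
A-\gamma B=\sum_i\E\bigl[f_i(\sigma_iX_i-\gamma X_i^2)\bigr]\le\E\max_i(\sigma_iX_i-\gamma X_i^2-b_i)+\frac1k\sum_ib_i+\la\delta,b\ra.
\]
Apply Lemma~\ref{lem:max}, and use $|\delta|^2-c\la\delta,b\ra\ge-c^2|b|^2/4\ge-\Ot(k^{-4})|\eps|^2$. The contribution is at least
\[
c\Bigl(\frac{|\eps|^2}k+k^{-2.1}\|C-I\|^2\Bigr)-\Ot(k^{-4})|\eps|^2-\negl.
\]
By~\eqref{eq:D}, this is at least $k^{-3.2}D-\negl$. By Lemma~\ref{lem:high} with $j=3$, the remaining levels contribute at least $-\Ot(k^{-4})D-\negl$.
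\end{proof}

\subsection{The maximum of correlated Gaussians}

To prove Lemma~\ref{lem:max}, we compare distribution functions. The following lemma is proved in Appendix~\ref{app:box}.

\begin{lemma}\label{lem:box}
Let $X$ be a centered Gaussian vector in $\R^k$ with unit variances and covariance $C\succeq ww^\top$. Let $z_1,\dots,z_k\ge2$ and $\kappa\ge0$. Suppose $u\in\R^k$ satisfies $u\le\kappa w$ coordinatewise and $|u|\ge\kappa$, and that the numbers $r_i=u_i-H(z_i)$ satisfy $|r_i|\le0.1$. Then
\[
\ln\Pr[X_i\le z_i\ \forall i]\ge-\sum_i\Lambda(z_i)-|r|^2+\Gamma,
\]
where $\Gamma=k^{-2.05}\|C-I\|^2$ if every $z_i$ lies in $[t+2,t+5]$, and $\Gamma=0$ otherwise.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:max} (assuming Lemma~\ref{lem:box}).]
Let $\psi(x)=x-\gamma x^2$ and
\[
s_i(x)=\sigma_ix-\gamma x^2-b_i=\psi(x)+\eps_i(x-\tau)-\tau\eps_i^2/4.
\]
Each $s_i$ is increasing on $(-\infty,2L]$. Let $Y=\max_is_i(X_i)$ and $\mathcal I=[\tau-1,L]$. On $\mathcal I$ we have $\psi'=1-o(1)$.

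Since $s_i(x)\le x+(x-\tau)^2/\tau$, the event $Y>\psi(L)$ requires some $|X_i|=\Omega(L^{3/4})$. So $\E(Y-\psi(L))_+$ is negligible. It follows that
\begin{equation}\label{eq:cdf}
\E Y-\E\psi(Z_*)\le\int_{\mathcal I}\bigl(\Phi(z)^k-\Pr[Y\le\psi(z)]\bigr)\psi'(z)\,dz+\negl.
\end{equation}

\paragraph{Thresholds.}
For $z\in\mathcal I$ we choose $z_i\in[\tau-2,2L]$ with $s_i(z_i)\le\psi(z)$. Call $i$ \emph{regular} if $|\eps_i|\le20/\tau$. For regular $i$, take
\[
z_i=z-d_i,\qquad d_i=\frac{\eps_i(z-\tau)}{\psi'(z)}+2\eps_i^2|z-\tau|.
\]
Then $|d_i|\le1.1|\eps_i||z-\tau|$. By concavity of $\psi$,
\[
s_i(z_i)-\psi(z)\le-2\psi'(z)\eps_i^2|z-\tau|-\eps_id_i\le0.
\]
For irregular $i$, take $z_i=\min(z,\tau+5)$. Then $|z_i-\tau|\le5\le\tau|\eps_i|/4$, so $s_i(z_i)\le\psi(z_i)\le\psi(z)$. In both cases $|z_i-z|\le L^2|\eps_i|$.

Apply Lemma~\ref{lem:box} with $\kappa=\sqrt k\,H(z)$ and $u_i=(1-\eps_i)H(z)$. We have $u\le\kappa w$ because $1-\eps_i\le1/\sigma_i$. We have $|u|\ge\kappa$ because $\sum_i\eps_i=-|\eps|^2/2\le0$. On $[\tau-2,2L]$, both $H$ and $|H'|$ are at most $k^{-1+o(1)}$. Hence $|r_i|\le k^{-1+o(1)}|\eps_i|$. Using $e^x\ge1+x$, we obtain
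\[
\Pr[Y\le\psi(z)]\ge\Phi(z)^k\Bigl(1-\sum_i\bigl(\Lambda(z_i)-\Lambda(z)\bigr)-k^{-2+o(1)}|\eps|^2+\Gamma\Bigr).
\]
For $z\in[\tau+3,\tau+4]$, every $z_i$ lies in $[t+2,t+5]$, and $\Phi^k\psi'\ge\frac12$. Thus~\eqref{eq:cdf} gives
\[
\E Y-\E\psi(Z_*)\le\sum_iR_i+k^{-2+o(1)}|\eps|^2-k^{-2.1}\|C-I\|^2+\negl,
\]
where $R_i=\int_{\mathcal I}\Phi(z)^k(\Lambda(z_i)-\Lambda(z))\psi'(z)\,dz$.

\paragraph{One coordinate at a time.}
We claim that $R_i\le o(t)\eps_i^2/k+\negl$. For irregular $i$, we have $R_i\le L\Lambda(\tau+5)\le e^{-4t}/k$, which suffices.

For regular $i$, write $\Lambda(z_i)-\Lambda(z)=H(z)d_i+\frac12\Lambda''(z')d_i^2$, with $z'$ between $z$ and $z_i$. Recall that $k\Phi^kH$ is the density of $Z_*$. The first term contributes at most
\[
\tfrac1k\bigl(\eps_i\E[Z_*-\tau]+2\eps_i^2\E|Z_*-\tau|\bigr)+\negl=o(\eps_i^2/k)+\negl.
\]
For the second term, first suppose $|z-\tau|\le1$. Then $|d_i|=O(1/t)$, so $\Lambda''(z')=O(t)H(z)$. This range contributes $O(t)\mathrm{Var}(Z_*)\eps_i^2/k=o(t)\eps_i^2/k$. If instead $z>\tau+1$, then $z'\ge\tau+\frac12$. So $\Lambda''(z')\le e^{-t/3}/k$, and this range contributes $o(\eps_i^2/k)$. The claim follows.

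Finally, $\sum_ib_i=-\tau|\eps|^2/4$. Since $\tau/4-o(t)\ge1$, the lemma follows.
\end{proof}

\section{Hardness of $\kcol$}\label{sec:hardness}

In this section we prove Theorem~\ref{thm:hard}. Fix a small $\eta>0$. Take $m,q,\mathcal S$ from Lemma~\ref{lem:steps} and $d,\iota$ from Lemma~\ref{lem:test}. Given a labeling $\phi$ of the vertices of a graph by $\Z_q$, call a pair $a,a'$ \emph{tight} if $|\phi(a)-\phi(a')|\le m$.

We view a symmetric stochastic matrix $A$ as a weighted graph, possibly with loops. A random edge is a uniformly random vertex together with one step of $A$.

\begin{lemma}\label{lem:weighted}
For every $\kappa>0$, it is $\NP$-hard to distinguish the following cases for a symmetric stochastic matrix $A$.
\begin{itemize}
\item \emph{Yes:} for some labeling $\phi$, the restriction $B$ of $A$ to tight pairs has operator norm at most $\kappa$.
\item \emph{No:} every $\Delta_k$-valued $f$ has $\E\la f(a),f(a')\ra\ge1-\alpha_k-5\eta$ on a random edge.
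\end{itemize}
\end{lemma}

\begin{proof}
Choose a rational $\theta>0$ with $2\sqrt{5\theta}\le\kappa$. Then choose integers $r$ with $(1-\theta/2)^r\le\theta$ and $J\ge6r/\theta$. Finally, take an instance from Theorem~\ref{thm:ug} with $\eps_0$ sufficiently small in terms of all these constants.

Let $\Omega=W\times\Z_q^R$. To draw a \emph{base pair}, choose the $U$-endpoint $u$ of a random edge, and two independent random edges $e=(u,w)$ and $e'=(u,w')$ at $u$. Draw $(x,y)$ as in the $\kcol$ test with $N=R$. Output $(w,x\circ\pi_e)$ and $(w',y\circ\pi_{e'})$. This distribution is symmetric, with uniform marginals.

The vertex set of $A$ is $\Omega^r\times\{0,\dots,2^J-1\}$. A random edge $((a,\sigma),(a',\sigma'))$ is drawn as follows:
\begin{itemize}
\item Independently for each $i\in[r]$: with probability $\theta$, coordinate $i$ \emph{jumps}, and $a_i,a_i'$ are independent and uniform. Otherwise $(a_i,a_i')$ is a base pair.
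\item Choose $\sigma$ and $j\in[J]$ uniformly. Obtain $\sigma'$ by resampling the lowest $j$ bits of $\sigma$.
\end{itemize}

\paragraph{Completeness}
Let $\ell$ satisfy a $1-\eps_0$ fraction of the edges, and define $\phi_0(w,x)=x_{\ell(w)}$ on $\Omega$. A base pair is tight for $\phi_0$ with probability at most $2\eps_0$.

Let $\Omega_0$ be the set of points whose base partner is tight with conditional probability more than $\theta/r$. Let $\Omega_{l+1}$ consist of $\Omega_l$ and the points whose partner lies in $\Omega_l$ with conditional probability more than $\theta/r$. By Markov's inequality, $\Omega_l$ has measure at most $2\eps_0(1+r/\theta)^{l+1}$. The \emph{height} $\mathrm{ht}$ of a point is the least $l$ for which it lies in $\Omega_l$, capped at $2^J$. For small $\eps_0$, at least half of the points have height $2^J$.

Call $i$ \emph{active} at $(a,\sigma)$ if $\mathrm{ht}(a_i)>\sigma$. Set $\phi(a,\sigma)=\phi_0(a_i)$ for the first active $i$, and set $\phi=0$ if there is none. For an integer $c$, let $\lambda_c(\sigma)$ be the least $l$ such that $\sigma$ and $c$ agree outside their lowest $l$ bits. Conditioned on $(a,\sigma)$, consider four events.
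\begin{enumerate}
\item No coordinate is active at $(a',\sigma')$. This has probability at most $(1-\theta/2)^r\le\theta$.
\item The first active coordinate of $(a,\sigma)$ exists, and it jumps or forms a tight pair. This has probability at most $2\theta$.
\item Some non-jumping $i$ has $\mathrm{ht}(a_i')\le\mathrm{ht}(a_i)-2$. This has probability at most $\theta$.
\item For some $i$, some integer $c\in[\mathrm{ht}(a_i)-2,\mathrm{ht}(a_i)]$ lies weakly between $\sigma$ and $\sigma'$, and $\lambda_c(\sigma')\le\lambda_c(\sigma)$. For fixed $c$, this requires $j\ge\lambda_c(\sigma)$ and then has probability at most $2^{\lambda_c(\sigma)-j}$. The total is at most $3r\cdot2/J\le\theta$.
\end{enumerate}

Suppose that none of these events occurs, and that the same holds with the endpoints exchanged. Let $i$ be the least coordinate active at either endpoint, say at $(a,\sigma)$. Then $i$ does not jump, $(a_i,a_i')$ is not tight, and the two heights differ by at most $1$. If $i$ were inactive at $(a',\sigma')$, then $c=\mathrm{ht}(a_i)-1$ would satisfy $\sigma\le c\le\sigma'$. The fourth event would then occur for one of the two orderings of the endpoints. So both endpoints use coordinate $i$, and the edge is not tight.

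Hence $B\le K+K^\top$ entrywise, where $K$ is the part of $A$ on which one of the four events occurs. The row sums of $K$ are at most $5\theta$, and its column sums are at most $1$. So $B$ has operator norm at most $2\sqrt{5\theta}\le\kappa$.

\paragraph{Soundness}
Let $\omega$ consist of the set of jumping coordinates, the index $j$, the bits of $\sigma$ that are kept, and the vertices $u_1,\dots,u_r$. (We draw $u_i$ even when $i$ jumps.) For $x=(x^1,\dots,x^r)\in\Z_q^{rR}$, define $f_\omega(x)$ as the expectation of $f(a,\sigma)$ under the following independent choices. For non-jumping $i$, set $a_i=(w,x^i\circ\pi_e)$, where $e=(u_i,w)$ is a random edge at $u_i$. The other $a_i$ and the lowest $j$ bits of $\sigma$ are uniform. Given $\omega$, the expectation in the lemma is the probability that $f_\omega$ fails the $\kcol$ test.

Suppose that $f$ violates the no case. By Lemma~\ref{lem:test}, with probability at least $\eta$ some coordinate of $f_\omega$ has low-degree influence exceeding $\iota$. So there is a block $i$, and a fixing of all of $\omega$ except $u_i$, for which such a coordinate lies in block $i$ with probability at least $\eta/r$. In this fixing $i$ does not jump.

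Let $g_w$ be the corresponding average of $f$ with $a_i=(w,x^i)$. Then $f_\omega$ is the average, over edges $e=(u_i,w)$, of $g_w$ with block $i$ permuted by $\pi_e$. Label each $u$ by such an influential coordinate when there is one. Label each $w$ by a random coordinate of block $i$ whose low-degree influence on $g_w$ is at least $\iota/2$; there are at most $2d/\iota$ of these. By convexity of influences, the expected fraction of satisfied edges is at least $\frac\eta r\cdot\frac\iota2\cdot\frac\iota{2d}>\eps_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
In the yes case of Lemma~\ref{lem:weighted}, the tight edges have total weight at most $\kappa$, and coloring by arcs cuts all the others. Loops are tight. So we may reject if they have weight more than $\kappa$, and delete them otherwise. Taking $\eta$ and $\kappa$ small proves part~1.

For part~2, let $\Delta=\lceil20\ln k/\eta^2\rceil$ and $\kappa=(4\Delta)^{-q}$. Let $A$ have $N$ vertices, and put $g=\lceil\log_2N\rceil+10$. Replace each vertex by a cloud of $M$ copies, where $M$ is a sufficiently large polynomial in $N$. Independently join each two distinct vertices, from clouds $a$ and $a'$ say, with probability $\Delta A_{aa'}/M$. Then delete all edges on cycles of length less than $g$. Call the resulting graph $G$.

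\paragraph{Completeness}
Give each vertex the label $\phi$ of its cloud. The expected number of cycles of length $l$ with more than $l/q$ tight edges is bounded by a sum of at most $2^l$ terms. Each term is $\Delta^l$ times the trace of a product of $l$ copies of $A$ and $B$, at least $l/q$ of which are $B$. The sum is at most $(2\Delta)^lN\kappa^{l/q}=N2^{-l}$. Summing over $l\ge g$, with probability at least $0.99$ every cycle of $G$ has at most a $1/q$ fraction of tight edges.

Replace each edge by two opposite arcs. If the edge is not tight, give both arcs length $1$. If it is tight, give them integer lengths $c(u,v)=-c(v,u)$, of absolute value at most $q/2$, such that $|\phi(v)-\phi(u)+c(u,v)|=m$. A cycle with $l\ge3$ edges has total length at least $l(1-\frac1q-\frac12)\ge0$. So there are no negative cycles, and shortest-path distances give an integer function $\phi'$ with $\phi'(v)-\phi'(u)\le c(u,v)$ on every arc.

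On tight edges this is an equality. On all other edges $\phi'$ changes by at most $1$. Hence the labeling $\phi+\phi'$ puts the endpoints of every edge at circular distance at least $m$, and $G$ is $k$-colorable.

\paragraph{Soundness}
Fix a $k$-coloring, and let $f(a)$ be the distribution of colors in cloud $a$. Put $T=\Delta NM/2$. Before deletion, the expected number of edges is between $T-\Delta N/2$ and $T$. The expected number of monochromatic edges is at least $(1-\alpha_k-5\eta)T-\Delta N/2$.

By Chernoff's bound, each count deviates by $\eta T$ with probability at most $2e^{-\eta^2T/3}$. This is small enough for a union bound over all $k^{NM}$ colorings. The expected number of deleted edges is at most $\sum_{l<g}\Delta^l\tr A^l\le Ng\Delta^g$, which is at most $\eta T/200$ for suitable $M$. So with probability at least $0.99$, the optimum of $G$ is at most $\alpha_k+O(\eta)$.
\end{proof}

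\appendix

\section{Proof of Lemma~\ref{lem:box}}\label{app:box}

For $\zeta\in\R$ and $\theta=H(\zeta)$, define
\[
g_\zeta(x)=e^{\theta x-\theta^2/2}\,\one[x\le\zeta+\theta]\,/\,\Phi(\zeta).
\]
Then $g_\zeta\varphi$ is the density of $\theta+Z$, where $Z$ is a standard Gaussian conditioned on $Z\le\zeta$. This density has mean zero. We begin with a product inequality for these functions.

\begin{lemma}\label{lem:product}
Let $X$ be a centered Gaussian vector in $\R^k$ with unit variances and covariance $C$. Then $\E\prod_ig_{\zeta_i}(X_i)\ge1$. If every $\zeta_i$ lies in $[t+1,t+6]$, then $\ln\E\prod_ig_{\zeta_i}(X_i)\ge k^{-2.05}\|C-I\|^2$.
\end{lemma}

\begin{proof}
Set $g_i^{(0)}=g_{\zeta_i}$. With $Z$ a standard Gaussian, define recursively
\[
p^{(j)}_{i,u}(v)=g_i^{(j)}\Bigl(\frac{u+v}{\sqrt2}\Bigr)\,g_i^{(j)}\Bigl(\frac{u-v}{\sqrt2}\Bigr),\qquad g_i^{(j+1)}(u)=\E p^{(j)}_{i,u}(Z).
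\]
Each $g_i^{(j)}$ is log-concave, by Pr\'ekopa's theorem. The function $g_i^{(j)}\varphi$ is the density of the normalized sum of $2^j$ independent samples from $g_{\zeta_i}\varphi$.

Let $\Pi_j=\E\prod_ig_i^{(j)}(X_i)$, and let $U,V$ be independent copies of $X$. Each $p^{(j)}_{i,u}$ is even and log-concave. Theorem~\ref{thm:sidak}, applied to $V$, therefore gives
\begin{equation}\label{eq:double}
\Pi_j^2=\E\prod_ip^{(j)}_{i,U_i}(V_i)\ge\E\prod_ig_i^{(j+1)}(U_i)=\Pi_{j+1}.
\end{equation}
By the local central limit theorem, $g_i^{(j)}$ converges pointwise to a positive function as $j\to\infty$. Fatou's lemma gives $\liminf_j\Pi_j>0$. Together with~\eqref{eq:double}, this implies $\Pi_j\ge1$ for all $j$.

For the second statement, we improve~\eqref{eq:double} at the single step $j=20$.

\paragraph{Curvature.}
Let $Z_1,\dots,Z_N$ be independent standard Gaussians with average $\bar Z$, and let $K_N(y)=\Pr[\max_l(Z_l-\bar Z)\le y]$. For $N=2^j$, conditioning on $\bar Z$ gives
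\begin{equation}\label{eq:explicit}
g_i^{(j)}(x)=e^{\theta_i\sqrt Nx-N\theta_i^2/2}\,\Phi(\zeta_i)^{-N}\,K_N\bigl(\zeta_i+\theta_i-x/\sqrt N\bigr).
\end{equation}
Let $\varphi_N$ be the density of $Z_1-\bar Z$. Conditioning on the largest variable gives $K_N'(y)=N\varphi_N(y)K_{N-1}(\frac{Ny}{N-1})$ for $y>0$. As $y\to\infty$, we have $K_{N-1}\to1$ and $K_{N-1}'\to0$. Differentiating once more, for fixed $N\ge3$ and large $y$ we get
\[
-(\ln K_N)''(y)\ge-K_N''(y)\ge\varphi_N(y).
\]

Take $N=2^{20}$. For $|x|\le3t$, the argument of $K_N$ in~\eqref{eq:explicit} lies in $[0.99t,\,1.003t+7]$. Hence $-(\ln g_i^{(20)})''\ge k^{-1.01}$ on $[-3t,3t]$.

Now let $|u|\le2t$ and $p=p^{(20)}_{i,u}$. The curvature bound and log-concavity give $-(\ln p)'(v)\ge k^{-1.01}\min(v,1)$ for $v\ge0$ in the interior of the support. By~\eqref{eq:explicit}, this support has length $O(t)$. So, with $\beta=k^{-1.02}$, the function $\tilde p(v)=p(v)e^{\beta v^2/2}$ is even and nonincreasing on $[0,\infty)$.

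\paragraph{A determinant gain.}
Let $p_1,\dots,p_k$ be functions of this kind. Let $V'$ be a centered Gaussian vector with covariance $C(I+\beta C)^{-1}$. By concavity of $\lambda/(1+\beta\lambda)$, each $V_i'$ has variance at most $1/(1+\beta)$. Theorem~\ref{thm:sidak} gives
\[
\E\prod_ip_i(V_i)=\frac{\E\prod_i\tilde p_i(V'_i)}{\sqrt{\det(I+\beta C)}}\ge\frac{\prod_i\E\tilde p_i(Z/\sqrt{1+\beta})}{\sqrt{\det(I+\beta C)}}=\frac{(1+\beta)^{k/2}}{\sqrt{\det(I+\beta C)}}\prod_i\E p_i(Z).
\]
The eigenvalues $\lambda$ of $C$ have average $1$ and satisfy $\beta\lambda\le1$. On this range, the second derivative of $\ln(1+\beta\lambda)$ is at most $-\beta^2/4$. The last fraction is therefore at least $1+\Gamma_0$, where $\Gamma_0=\beta^2\|C-I\|^2/16\le1$.

Substituting into~\eqref{eq:double} yields
\[
\Pi_{20}^2\ge\Pi_{21}+\Gamma_0\E\Bigl[\one[\|U\|_\infty\le2t]\prod_ig_i^{(21)}(U_i)\Bigr].
\]
We have $\sum_i\theta_i\le kH(t+1)\le1$ and $\Phi(t+1)^k=1-o(1)$. By~\eqref{eq:explicit}, the product has $L^2$-norm $O(1)$. The event $\|U\|_\infty>2t$ has probability $o(1)$, so the expectation is at least $\Pi_{21}-o(1)\ge\frac12$. Thus $\Pi_0^{2^{21}}\ge\Pi_{20}^2\ge1+\Gamma_0/2$, which proves the lemma.
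\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:box}]
We first find $\theta\in(0,\infty)^k$ and $\zeta\in\R^k$ such that
\begin{equation}\label{eq:tilt}
\theta_i=H(\zeta_i),\qquad\zeta=z+(C-I)\theta.
\end{equation}
These are the stationarity conditions for
\[
\tfrac12\theta^\top C\theta+\sum_i\int_0^{\theta_i}\bigl(z_i-s-H^{-1}(s)\bigr)\,ds.
\]
The integrand is integrable at $0$ and tends to $-\infty$ there. It tends to $z_i>0$ as $s\to\infty$. So the minimum over $\theta\ge0$ is attained at an interior point.

When every $z_i$ lies in $[t+2,t+5]$, we instead apply Brouwer's theorem to the map $\theta\mapsto H(z+(C-I)\theta)$ on $[0,H(t+1)]^k$. Since $kH(t+1)\le1$, this box is mapped into itself, and the solution has $\zeta_i\in[t+1,t+6]$.

Shifting the Gaussian measure by $C\theta$ and using~\eqref{eq:tilt}, we get
\[
\Pr[X\le z]=e^{-\theta^\top C\theta/2}\E\bigl[e^{\la\theta,X\ra}\one[X\le\zeta+\theta]\bigr]=e^{-\theta^\top(C-I)\theta/2}\prod_i\Phi(\zeta_i)\cdot\E\prod_ig_{\zeta_i}(X_i).
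\]
Define $B_i(\theta_i)=\Lambda(z_i)-\Lambda(\zeta_i)-\theta_i(\zeta_i-z_i)$, regarding $\zeta_i$ as the function $H^{-1}(\theta_i)$. By Lemma~\ref{lem:product} and~\eqref{eq:tilt},
\[
\ln\Pr[X\le z]\ge-\sum_i\Lambda(z_i)+\tfrac12\theta^\top(C-I)\theta+\sum_iB_i(\theta_i)+\Gamma.
\]

It remains to bound the two middle terms below by $-|r|^2$. Put $a_i=H(z_i)\le0.1$. Then $B_i(a_i)=B_i'(a_i)=0$ and $B_i''=1/\Lambda''(\zeta_i)$. So $q_i(s)=B_i(s)-\frac12(s-a_i)^2$ is convex, with $q_i''\ge1$ on $(0,\frac14]$. Since $a_i+|r_i|\le\frac14$, it follows that
\[
q_i(s)+(s-a_i)r_i\ge-r_i^2/2\qquad\text{for all }s>0.
\]
The hypotheses on $u$ give
\[
\tfrac12\theta^\top C\theta\ge\tfrac12\la\theta,w\ra^2\ge\kappa\la\theta,w\ra-\tfrac12\kappa^2\ge\la\theta,u\ra-\tfrac12|u|^2.
\]
The two middle terms are therefore at least
\[
-\tfrac12|\theta-u|^2+\tfrac12|\theta-a|^2+\sum_iq_i(\theta_i)=-\tfrac12|r|^2+\sum_i\bigl(q_i(\theta_i)+(\theta_i-a_i)r_i\bigr)\ge-|r|^2.\qedhere
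\]
\end{proof}

\section{Proof of Lemma~\ref{lem:response}}\label{app:response}

In this appendix, $\mathrm{poly}$ denotes a quantity which is at most a fixed power of $k$. For $i\ne j$, let $\nu=(e_i-e_j)/\sqrt2$, and write $x=x^0+y\nu$ with $x^0\perp\nu$.

\paragraph{The unperturbed problem.}
The function $S$ depends only on the first $k$ coordinates, so in this paragraph we work in $\R^k$. With $c=\rho/\sqrt{1-\rho^2}$ and $Z$ a standard Gaussian vector, $S_j(x)=\Pr[Z-cx\in A_j]$. By symmetry, $S_i(x)=S_j(x^0-y\nu)$. Let $Y=-\la Z,\nu\ra$, which is nonnegative on $A_j$. Then
\[
S_j(x)-S_i(x)=e^{-c^2|x|^2/2}\E\bigl[\one_{A_j}(Z)\,e^{-c\la Z,x^0\ra}\,2\sinh(cyY)\bigr]=:y\,\kappa_{ij}(x).
\]
Clearly $\kappa_{ij}>0$, so $f^*$ minimizes $\la\cdot,S\ra$.

We have $\E[\one_{A_j}Y]=\rho\tau/\sqrt2\ge1/k$. Hence the vector $\bar z=\E[\one_{A_j}YZ]/\E[\one_{A_j}Y]$ has norm at most $k$. Jensen's inequality gives
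\begin{equation}\label{eq:kappa}
1/\kappa_{ij}(x)\le k^2\exp\bigl(c^2|x|^2/2+c\la\bar z,x^0\ra\bigr).
\end{equation}
Since $c^2k\le1$ and $c|\bar z|\le2$, the right side has $L^p$-norm $O(k^2)$ for every fixed $p$. Differentiating the Gaussian density shows that $|\partial_\nu^2(S_j-S_i)|\le4c^2\le1$.

\paragraph{Exceptional sets.}
Let $g=Ee$, and let $\psi=E\xi$ for an arbitrary unit vector $\xi\in L^2(\R^n;\R^k)$. Write $g_{ij}=g_i-g_j$ and $\psi_{ji}=\psi_j-\psi_i$. We will show that
\begin{equation}\label{eq:linear}
\la f_s-f^*,\psi\ra=s\varphi(0)\sum_{i\ne j}\E_{x^0}\Bigl[\one_{\Sigma_{ij}}\frac{(g_{ij})_+\,\psi_{ji}}{\kappa_{ij}}\Bigr]+O(\mathrm{poly}\cdot s^{3/2}).
\end{equation}
Here $\Sigma_{ij}$ is the set of $x^0$ for which $x_i^0=x_j^0$ is the largest of the first $k$ coordinates.

By hypercontractivity, $g_{ij}$, $\psi_{ji}$, and their first two derivatives in the direction $\nu$ have $L^p$-norm $O(1)$, for fixed $p$ and large $k$. Define
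\[
G_{ij}(x^0)=\sup_{|y|\le1}\max\bigl\{1/\kappa_{ij},\ |g_{ij}|,\ |\partial_\nu g_{ij}|,\ |\psi_{ji}|,\ |\partial_\nu\psi_{ji}|\bigr\}.
\]
Using~\eqref{eq:kappa} and the inequality $\sup_{[-1,1]}|u|\le\int_{-1}^1(|u|+|u'|)$, we get $\|G_{ij}\|_p=O(k^2)$. In particular, the sum in~\eqref{eq:linear} is a bounded linear functional of $\xi$ which does not depend on $s$. So~\eqref{eq:linear} implies the lemma.

Set $b=s^{-1/20}$ and $\delta=sb^2=s^{0.9}$. Call $x$ \emph{bad} if some $i\ne j$ have $G_{ij}(x^0)>b$ or $|g_{ij}(x)|/\kappa_{ij}(x)\ge1/s$. By Markov's inequality with $p=80$, this has probability at most $\mathrm{poly}\cdot s^4$. Call $x$ \emph{crowded} if three of $x_1,\dots,x_k$ lie in an interval of length $3\delta$. This has probability at most $\mathrm{poly}\cdot\delta^2$.

\paragraph{Moving one interface.}
We have
\[
\la f_s-f^*,\psi\ra=\sum_{i\ne j}\E[\chi_{ij}\psi_{ji}],\qquad\text{where }\chi_{ij}=\one_{A_i}\cdot(f_s)_j.
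\]
We compare $\chi_{ij}$ with the indicator $\tilde\chi_{ij}$ of the event that $x^0\in\Sigma_{ij}$ and $0<y<s\,g_{ij}(x^0)/\kappa_{ij}(x^0)$.

Almost everywhere, $f_s(x)$ is supported on the indices which minimize $S(x)+sg(x)$. Let $x$ be neither bad nor crowded. If $\chi_{ij}(x)>0$, then $y\kappa_{ij}(x)\le sg_{ij}(x)$. This forces $y<1$, and then $y\le\delta$. Likewise, $\tilde\chi_{ij}(x)=0$ unless $0<y\le\delta$.

Suppose, then, that $0<y\le\delta$. Since $x$ is not crowded, $x\in A_i$ if and only if $x^0\in\Sigma_{ij}$. In that case, no index other than $i$ and $j$ can receive any mass. So $\chi_{ij}(x)$ is $1$ if $y\kappa_{ij}(x)-sg_{ij}(x)$ is negative, and $0$ if it is positive. Taylor expansion gives
\[
y\kappa_{ij}(x)-sg_{ij}(x)=y\kappa_{ij}(x^0)-sg_{ij}(x^0)+O(\delta^2).
\]
As $\kappa_{ij}(x^0)\ge1/b$, we conclude that $\chi_{ij}(x)=\tilde\chi_{ij}(x)$ unless $y$ lies in an interval of length $O(b\delta^2)$ determined by $x^0$.

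In total, $\chi_{ij}=\tilde\chi_{ij}$ outside a set of probability $\mathrm{poly}\cdot s^{7/4}$. By H\"older's inequality with exponents $8/7$ and $8$, replacing one by the other costs at most $\mathrm{poly}\cdot s^{3/2}$.

Finally, integrate $\tilde\chi_{ij}\psi_{ji}$ over $y$. When $G_{ij}(x^0)\le b$, we have $\varphi(y)\psi_{ji}(x)=\varphi(0)\psi_{ji}(x^0)+O(b\delta)$ on $[0,\delta]$. This gives the main term of~\eqref{eq:linear}, with error $O(b\delta^2)$. By Cauchy--Schwarz, the points with $G_{ij}(x^0)>b$ contribute at most $\mathrm{poly}\cdot s^2$ to either side. This proves~\eqref{eq:linear}.\qed

\end{document}
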